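\documentclass[a4paper]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{acorollary}[atheorem]{Corollary}
\newtheorem*{question*}{Question}

\def\bZ{\mathbb Z}\def\bQ{\mathbb Q}\def\bC{\mathbb C}\def\bP{\mathbb P}
\def\CP{\mathbb CP}\def\db{\bar\partial}\def\lra{\longrightarrow}
\def\cS{\mathcal S}\def\cX{\mathcal X}\def\cY{\mathcal Y}\def\cP{\mathcal P}
\def\fd{\mathfrak d}\def\fT{\mathfrak T}\def\scan{\mathfrak s}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator*{\colim}{colim}

\title[The scanning map and spaces of symplectic surfaces]{The scanning map and the stable homology of spaces of symplectic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

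\begin{document}

\begin{abstract}
Let $L$ be a line bundle of degree $n$ on a Riemann surface of genus $g$. We prove that the space of all closed symplectic surfaces of degree $d$ in $L$ has the same integral homology as its subspace of algebraic curves in degrees at most $\frac{n-2g-3}{2}$, for every $d\geq 2$. We deduce that the scanning map computes the stable homology of these spaces of symplectic surfaces. The main tool is a deformation of singular pseudo-holomorphic curves into holomorphic ones that fixes their jets along several fibres.
\end{abstract}
\maketitle

\section{Introduction}

Let $\pi\colon L\to\Sigma$ be a holomorphic line bundle of degree $n\geq 2g+1$ on a compact connected Riemann surface of genus $g$. Its total space is the complement of a section $\Sigma_\infty$ in a ruled surface $\bar L$, on which we fix any K\"ahler form $\omega$. For $d\geq2$, let $\cS_d(L)$ be the space, with the $C^\infty$ topology, of closed embedded symplectic surfaces in $L$ of class $d[\Sigma]$.

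The Grassmannian of symplectic planes deformation retracts onto that of complex lines. These surfaces are therefore almost-complex hypersurfaces in the sense of Alonso and Cantero-Mor\'an \cite{AC}, and there is a \emph{scanning map}
\[
\scan\colon \cS_d(L)\lra \Gamma_c(\bP(TL\oplus\epsilon))_d
\]
to the space of compactly supported sections of degree $d$. For algebraic hypersurfaces, Aumonier showed that scanning is a homology isomorphism in a range \cite{Au1,Au2}. We prove that this persists for symplectic surfaces.

\begin{atheorem}\label{thm:a}
The scanning map induces an isomorphism on integral homology in degrees $*\leq\min\left(\frac{n-2g-3}{2},\,d-3\right)$.
\end{atheorem}

\subsection{The inclusion of the algebraic curves}
Let $U_d(L)\subset\cS_d(L)$ be the space of smooth curves with equation
\[
w^d+a_1w^{d-1}+\dots+a_d=0,\qquad a_k\in H^0(\Sigma,L^k).
\]
Theorem \ref{thm:a} is a consequence of our main result, whose range does not depend on $d$.

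\begin{atheorem}\label{thm:b}
The group $H_i(\cS_d(L),U_d(L);\bZ)$ vanishes for $i\leq\frac{n-2g-1}{2}$.
\end{atheorem}

We also obtain a symplectic counterpart of Tommasi's stability theorem \cite{To}.

\begin{acorollary}\label{cor:c}
In degrees $*\leq\frac{n-2g-3}{2}$,
\[
H^*(\cS_d(L);\bQ)\cong\Lambda(x_1,x_3)\otimes\bQ[y_1,\dots,y_{2g}],\qquad |x_i|=i,\quad |y_j|=2 .
\]
In particular, in this range it is independent of $n$, $d$ and $\omega$.
\end{acorollary}

The case $i=0$ of Theorem \ref{thm:b} is an instance of the symplectic isotopy problem. In $\CP^2$, this problem was solved in low degrees by Gromov \cite{Gr}, Sikorav \cite{Si} and Shevchishin \cite{Sh}, and up to degree $17$ by Siebert and Tian \cite{ST2}. Solutions in all degrees were recently given by Gu, whose preprint we know only through \cite[\S1.1]{LLS}, and by Li, Li and Sun \cite{LLS}. The latter also classify factorizations of powers of the full twist into half twists. These results concern path components. Hind and Ivrii \cite{HI} showed that certain spaces of symplectic \emph{sections} are contractible. We know of no earlier computation of the homology of spaces of symplectic multisections in an unbounded range.

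\subsection{Almost-complex hypersurfaces}
Alonso and Cantero-Mor\'an ask for the relative cohomology of the algebraic hypersurfaces of projective space inside the almost-complex ones. Their almost-complex hypersurfaces are formal objects. Theorem \ref{thm:b} treats the rigid form of this question in complex dimension two, since the symplectic surfaces are exactly the curves that are holomorphic for some tame almost-complex structure.

Every symplectic surface $\Sigma$ with $c_1(\Sigma)\geq3$ in a symplectic $4$-manifold has a neighbourhood of the form $(L,\omega)$, and $n-2g-1=c_1(\Sigma)-3$. For instance, Theorem \ref{thm:b} applies for $i\leq\frac{3e-3}{2}$ to surfaces of any degree in a neighbourhood of a plane curve of degree $e$. The punctured plane itself is the case $(g,n)=(0,1)$, where our range reduces to $i=0$. So the following question is not settled here.

\begin{question*}
Does the analogue of Theorem \ref{thm:b} hold in $\CP^2$, in a range that grows with $d$?
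\end{question*}

\subsection{Techniques}
Following Siebert and Tian \cite{ST1,ST2}, we describe curves by a Cauchy--Riemann equation for the coefficients of a monic polynomial. This equation is not differentiable at polynomials with multiple roots. In Section \ref{s:cr} we make it smooth by replacing clusters of roots with their means. We then prove a form of automatic transversality \cite{Gr,HLS} that is uniform over all reduced curves and survives the smoothing. This lets us deform singular curves to holomorphic ones while their jets along several fibres stay fixed.

In Section \ref{s:hom} we feed this into a resolution of the discriminant in the manner of Vassiliev \cite{Va}, written with alternating sheaves as in \cite{GM,DH}. The appendix passes from symplectic surfaces to polynomials, by an inflation argument like the one used for sections in \cite{HI}.

\section{Cauchy--Riemann equations for monic polynomials}\label{s:cr}

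We first study the linearized equation, and then prove the deformation theorem, Theorem \ref{thm:def}. All bundles carry fixed Hermitian metrics. We use standard elliptic theory \cite[Appendices B and C]{MS} and the \emph{similarity principle}: a $W^{1,4}$ section $\sigma$ of a holomorphic line bundle on $\Sigma$ with $|\db\sigma|\leq C|\sigma|$ either vanishes identically or has finitely many zeros, all of positive index.

\subsection{Polynomials, roots and jets}
Put $E=L\oplus\dots\oplus L^d$. A \emph{polynomial} is a smooth section $(a_1,\dots,a_d)$ of $E$, written $P(z,w)=w^d+a_1(z)w^{d-1}+\dots+a_d(z)$. Its roots are $w_i(z)\in L_z$, and we set $M(P)=1+\sup_{i,z}|w_i(z)|$.

Where the roots are distinct they are coordinates on the fibre of $E$. A vector $\xi=(\xi_1,\dots,\xi_d)\in E_z$ then has \emph{root components} $v_i\in L_z$, with
\begin{equation}\label{eq:roots}
\xi=-\sum_i v_i\,\frac{P}{w-w_i},\qquad |\xi_k|\leq 2^d M(P)^{k-1}\sum_i|v_i| .
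\end{equation}

A \emph{velocity field} is a smooth fibre-preserving map $B\colon E\to\bar K_\Sigma\otimes E$ whose root components extend to smooth functions $V_i(z,w_1,\dots,w_d)$. The equation $\db P=B(P)$ says that $\db w_i=V_i$. Suppose that the real derivatives $\partial V_i/\partial w_j$ have norm at most $\Lambda$. Exchanging two roots gives $|V_i-V_j|\leq2\Lambda|w_i-w_j|$, so every solution satisfies
\begin{equation}\label{eq:disc}
|\db\Disc P|\leq 2d^2\Lambda\,|\Disc P| .
\end{equation}
We call $P$ \emph{reduced} if $\Disc P\not\equiv0$. By \eqref{eq:disc}, a reduced solution has multiple roots over only finitely many points.

Set $\ell=n-2g+1$. An effective divisor $\fd$ on $\Sigma$ is \emph{admissible} if its degree is at most $\ell$ and its multiplicities are at most $2$. We write $q$ for a section of $\mathcal O(\fd)$ with divisor $\fd$. The \emph{jet} $j_\fd P$ consists of the values of $P$ at the points of $\fd$ and the values of $\partial P/\partial z$ at the double points. The jets form a complex vector space of dimension $d\deg\fd$.

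\subsection{An estimate for multivalued sections}
Let $N$ be a holomorphic line bundle of negative degree on $\Sigma$. A \emph{multivalued section} $\eta$ of $N$ assigns to each $z$ an unordered tuple $(\eta_1,\dots,\eta_d)$ in $N_z$. We require that it be locally given by $d$ smooth sections outside a finite set, and that its elementary symmetric functions $\sigma_k(\eta)$ lie in $W^{1,4}(N^k)$.

\begin{lemma}\label{lem:multi}
There is a constant $C$, depending only on $N$, $d$ and $\Lambda$, with the following property. If $|\db\eta_i|\leq\Lambda|\eta_i|+e$ for all $i$ and some function $e\geq0$, then $\sup|\eta_i|\leq C\|e\|_{L^4}$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence with $\sup|\eta_i|=1$ and $\|e\|_{L^4}\to0$. By the Leibniz rule,
\[
|\db\sigma_k(\eta)|\leq k\Lambda\,\sigma_k(|\eta_1|,\dots,|\eta_d|)+d\,2^de .
\]
So the $\sigma_k(\eta)$ are bounded in $W^{1,4}$, and a subsequence converges weakly and uniformly. The tuples then converge uniformly to a nonzero tuple $\eta$, which satisfies the displayed inequality with $e=0$.

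Let $k\geq1$ be the largest index with $\sigma_k(\eta)\not\equiv0$. At each point at most $k$ of the $\eta_i$ are nonzero, so $\sigma_k(|\eta_1|,\dots,|\eta_d|)=|\sigma_k(\eta)|$. The similarity principle now gives $\deg N^k\geq0$, a contradiction.
\end{proof}

\subsection{The linearized equation}
The linearization of $\db P=B(P)$ at a solution is the real-linear Cauchy--Riemann operator $D=\db-dB(P)$ on $E$.

\begin{proposition}\label{prop:lin}
Given $\Lambda$ and an admissible divisor $\fd$, there are $\varepsilon,C>0$ with the following property. Let $P$ be a reduced solution for some velocity field. Suppose that along $P$ all $\partial V_i/\partial w_j$ have norm at most $\Lambda$, and that those with $i\neq j$ vanish outside a subset $\Omega\subset\Sigma$ of area at most $\varepsilon$. Then:
\begin{itemize}
\item[(i)] The map $\xi\mapsto(D\xi,j_\fd\xi)$ is surjective.
\item[(ii)] If $f$ is a smooth section of $\bar K_\Sigma\otimes E$ whose root components satisfy $|f_i|\leq\Lambda|q|$, then there is a smooth $\xi$ with
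\[
D\xi=f,\qquad j_\fd\xi=0,\qquad \|\xi_k\|_{L^1}\leq C\,M(P)^{k-1}.
\]
\end{itemize}
\end{proposition}

\begin{proof}
Consider $D_\fd=q^{-1}Dq$ on $E(-\fd)$. Its zeroth order term is bounded, because $|\bar q/q|=1$. Hence $D_\fd\colon W^{1,4}\to L^4$ is Fredholm, of real index $\operatorname{ind}D-2d\deg\fd$.

Let $\phi$ be a $W^{1,4}$ section of $K_\Sigma\otimes E(-\fd)^*$, smooth away from $\fd$. Its dual root components are $\eta_i=-\langle\phi,P/(w-w_i)\rangle$. They lie in $N=K_\Sigma\otimes L^{-1}(\fd)$, which has negative degree since $\deg\fd\leq\ell$. Their symmetric functions are polynomials in $\phi$ and the $a_k$, so they form a multivalued section.

Away from a finite set, $D$ is given in root components by $v\mapsto(\db v_i-\sum_j\frac{\partial V_i}{\partial w_j}v_j)_i$. The formal adjoint of $D_\fd$ for the pairing $\operatorname{Re}\int_\Sigma\langle\,,\rangle$ therefore satisfies
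\[
|\db\eta_i|\leq\Lambda|\eta_i|+|(D_\fd^*\phi)_i|+d\Lambda\,\mathbf 1_\Omega\sup|\eta_j| .
\]
Apply Lemma \ref{lem:multi}. For small $\varepsilon$ the last term is absorbed, and we get
\begin{equation}\label{eq:est}
\sup|\eta_i|\leq C\,\bigl\|\max_i|(D^*_\fd\phi)_i|\bigr\|_{L^4}.
\end{equation}

(i) By elliptic regularity \eqref{eq:est} applies to the cokernel of $D_\fd$, which is therefore zero. The same holds for $D$, by taking $\fd=0$. Suppose that $D\xi=0$ and $j_\fd\xi=0$. Then $\db\xi$ vanishes at the points of $\fd$, so $\xi/q$ is bounded and lies in $\ker D_\fd$. Comparing indices shows that $j_\fd$ is surjective on $\ker D$.

(ii) We have $|\int\langle\phi,f/q\rangle|\leq C\sup|\eta_i|$. By \eqref{eq:est} and the Hahn--Banach theorem, the equation $D_\fd\xi'=f/q$ has a weak solution whose root components have $L^{4/3}$ norm at most $C$. Elliptic regularity makes $\xi'$ continuous and $\xi=q\xi'$ smooth. Thus $j_\fd\xi=0$, and the bound follows from \eqref{eq:roots}.
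\end{proof}

\subsection{Clusters of roots}
In the next lemma, $P$ is a monic polynomial of degree $d$ with constant coefficients.

\begin{lemma}\label{lem:cluster}
For each $\delta>0$ there are smooth functions $\rho_i\colon\bC^d\to\bC$, $1\leq i\leq d$, equivariant under permutations and rigid motions, such that:
\begin{itemize}
\item[(i)] $|\rho_i-w_i|\leq2\delta$, and $|d\rho_i|$ is bounded independently of $\delta$;
\item[(ii)] $\rho_i=w_i$ for all $i$ if the $w_j$ are pairwise more than $2\delta$ apart;
\item[(iii)] if $c$ is a root of $P_0$, then for $P$ near $P_0$ the value of $\rho_i$ is the same for all roots $w_i$ of $P$ near $c$, and is a smooth function of the coefficients of $P$.
\end{itemize}
\end{lemma}

\begin{proof}
By rescaling we may take $\delta=1$. Let $G$ range over the images of the unit square grid under rigid motions, with the invariant probability measure. Let $r$ be the distance from the set of roots to $G$. For each side of a cell, choose a complex affine function $l$ whose real part on the cell is the distance to that side. If $r>0$, put
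\[
I_G(P)=\sum_{\text{cells}}\ \sum_{\text{sides}}\ \sum_{w_j,w_k\text{ in the cell}}\operatorname{Re}\frac1{l(w_j)+\overline{l(w_k)}} .
\]
Each term is positive, and $\frac1{2r}\leq I_G\leq\frac{2d^2}r$. Let $m_{G,i}$ be the mean of the roots in the cell of $w_i$. Both $I_G$ and the mean of the roots in a given cell are expressed by contour integrals of $P'/P$, so they are smooth in the coefficients of $P$ where $r>0$.

Choose a smooth $h\geq0$ that is $1$ on $[0,16d^3]$ and $0$ beyond $32d^3$. Set $\lambda_G=h(I_G)$, extended by zero to $r=0$. On its support $r\geq1/(64d^3)$, so $\lambda_G$ is smooth in $P$, with uniformly bounded derivatives in the roots. With probability at least $\frac12$ we have $r\geq1/(8d)$, and then $\lambda_G=1$. Hence
\[
\rho_i=w_i+\frac{\int\lambda_G\,(m_{G,i}-w_i)\,dG}{\int\lambda_G\,dG}
\]
has all the stated properties.
\end{proof}

By equivariance, the lemma applies in the fibres of $L$.

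\subsection{Deformation to holomorphic polynomials}
Let $\mathcal B$ be the vector space of expressions $\beta=\sum_{j<d}\beta_jw^j$ with $\beta_j\in\Omega^{0,1}(\Sigma,L^{1-j})$. Let $\cY$ be the space of pairs $(P,\beta)$ with $P$ reduced and
\begin{equation}\label{eq:Y}
\db P+\beta P_w\equiv0\pmod P .
\end{equation}
This is the equation of the velocity field $V_i=\beta(z,w_i)$. Proposition \ref{prop:lin} applies to it, with $\Omega=\emptyset$.

\begin{theorem}\label{thm:def}
Let $(P_s,\beta_s)$ be a smooth family in $\cY$, parametrized by a closed manifold $T$. Let $\fd$ be an admissible divisor such that each $P_s$ has distinct roots over at least one point of $\fd$. Then the family is homotopic in $\cY$ to a family with $\beta=0$, by a homotopy that keeps each $j_\fd P_s$ fixed.
\end{theorem}

\begin{proof}
\emph{Step 1: we may assume that the coefficients of $\beta_s$ are $O(|q|)$.} Work in coordinates centred at a point of $\fd$, and let a superscript $0$ denote restriction to $z=0$. Put
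\[
\gamma=\bar z\beta^0+z\bar z\beta_z^0+\tfrac12\bar z^2(\beta^0_{\bar z}-\beta^0\beta^0_w),\qquad \zeta_\lambda=w-\lambda\chi(z)\gamma,\qquad 0\leq\lambda\leq1,
\]
where $\chi$ is a cutoff equal to $1$ near $0$. If its support is small, $\zeta_\lambda$ is injective and holomorphic in $w$ on a disc containing all the roots. Replace the roots $w_i$ by $\zeta_\lambda(w_i)$. Replace $\beta$ by the remainder of $((\db+\beta\partial_w)\zeta_\lambda)\circ\zeta_\lambda^{-1}$ modulo the new polynomial.

This is a homotopy in $\cY$. It fixes the jets, because $\bar z$ divides $\gamma$. Direct substitution gives $(\db+\beta\partial_w)\zeta_1=O(|z|^2)$.

\emph{Step 2: a bounded equation.} Choose a compactly supported smooth function $\tau$ on $L$ that equals $1$ within fibrewise distance $2$ of all roots of all $P_s$. For $\delta\leq1$, define
\[
V_i=\tau(z,\rho_i)\,\beta_s(z,w_i).
\]
By Lemma \ref{lem:cluster}(iii), the numbers $\tau(z,\rho_i)$ are the values of a locally constant function of $w$ near the roots, which depends smoothly on $(z,P)$. Let $\tilde\beta_s(P)$ be the remainder modulo $P$ of the product of this function with $\beta_s$. It is smooth in $(s,z,P)$, and $V_i=\tilde\beta_s(P)(w_i)$. So the $V_i$ define a velocity field $B_s$. Consider the system
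\begin{equation}\label{eq:system}
\db P=tB_s(P),\qquad j_\fd P=j_\fd P_s,\qquad (s,t)\in T\times[0,1].
\end{equation}
Its solutions are reduced, by the hypothesis on $\fd$, and so give points $(P,t\tilde\beta_s(P))$ of $\cY$. At $t=1$ we have the solution $P_s$, which gives $(P_s,\beta_s)$. It remains to continue this family of solutions to $t=0$.

\emph{Step 3: bounds independent of $\delta$.} By Step 1 and Lemma \ref{lem:cluster}(i), there is a $\Lambda$ independent of $\delta$ with $|V_i|\leq\Lambda|q|$ and $|\partial V_i/\partial w_j|\leq\Lambda$ everywhere. Put
\[
\nu(P)=1+\max_k\|a_k\|_{L^1}^{1/k}.
\]
For a solution, \eqref{eq:roots} and the elliptic estimate give $\|a_k\|_{\infty}\leq C(M^{k-1}+\nu^k)$. Since $M\leq1+2\max_k\|a_k\|_\infty^{1/k}$, it follows that $M\leq C\nu$.

We claim that, for any $R$, Proposition \ref{prop:lin} applies to all solutions with $\nu\leq R$ once $\delta$ is small enough. By Lemma \ref{lem:cluster}(ii), we may take for $\Omega$ the set where two roots are within $2\delta$. If the claim fails, there are solutions with $\nu\leq R$ and $\delta\to0$ for which $\Omega$ has area greater than $\varepsilon$. They are bounded in $W^{1,4}$, so a subsequence converges weakly and uniformly, with $s$ converging too. The limit satisfies \eqref{eq:disc} and has distinct roots over a point of $\fd$. Its discriminant thus has finitely many zeros. Hence the area of $\Omega$ tends to zero, a contradiction.

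\emph{Step 4: the flow.} For such $R$ and $\delta$, Proposition \ref{prop:lin}(i) shows that the solutions of \eqref{eq:system} with $\nu<R$ form a finite-dimensional manifold that submerses to $T\times[0,1]$. Apply part (ii) with $f=-B_s(P)$, and use a partition of unity. We obtain a smooth vector field on this manifold with
\[
\dot s=0,\qquad \dot t=-1,\qquad \|\dot a_k\|_{L^1}\leq C_1\nu^{k-1},
\]
where $C_1$ is independent of both $R$ and $\delta$.

Let $\nu_0=\max_s\nu(P_s)$, and let $\nu_*$ be the supremum of $\nu$ along a trajectory that starts at $(s,1,P_s)$. Then
\[
\nu_*\leq1+\max_k\bigl(\nu_0^k+C_1\nu_*^{k-1}\bigr)^{1/k},
\]
so $\nu_*\leq R_1$ for a constant $R_1$ depending only on $\nu_0$, $C_1$ and $d$. Now choose $R=R_1+1$, and then choose $\delta$. The solutions with $\nu\leq R_1$ form a compact set, by elliptic regularity. So all these trajectories reach $t=0$.
\end{proof}

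\section{The homology of the space of symplectic surfaces}\label{s:hom}

We first recall how to resolve a discriminant. We then apply the resolution to finite-dimensional approximations of $\cY$, which gives Theorem \ref{thm:b}. Finally we deduce Theorem \ref{thm:a} and Corollary \ref{cor:c}.

\subsection{Resolutions of discriminants}\label{ss:res}
Let $Y$ be a complex manifold of dimension $N$, and let $p\colon\Delta\to Y$ be a proper map of locally compact spaces with finite fibres. For a sheaf $F$ on $Y$, put $h_i(F)=H_c^{2N-i}(Y;F)$. Let $\Delta_k$ be the space of $k$-element subsets of the fibres of $p$, with projection $p_k\colon\Delta_k\to Y$. In particular $\Delta_0=Y$. Set
\[
F_k=\Lambda^k(p_*\bZ)\cong(p_k)_!\,\bZ^{\mathrm{sgn}}.
\]
The isomorphism is induced by including the tuples of distinct points in the $k$-fold fibre product of $\Delta$, and is checked on stalks.

Exterior multiplication by $1\in p_*\bZ$ makes $F_\bullet$ a complex, which is exact over $p(\Delta)$. Writing $Q_k=\ker(F_k\to F_{k+1})$, we get exact sequences
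\begin{equation}\label{eq:ses}
0\lra Q_k\lra F_k\lra Q_{k+1}\lra0 .
\end{equation}
By Poincar\'e duality, $h_i(Q_0)=H_i(Y\setminus p(\Delta))$.

\begin{lemma}\label{lem:dim}
If $p_m(\Delta_m)$ is a countable union of smooth images of manifolds of real dimension at most $2N-r$, then $h_i(Q_m)=0$ for $i<r$.
\end{lemma}

\begin{proof}
The support of a local section of $Q_m$ is a locally closed subset of $Y$ contained in $p_m(\Delta_m)$, so it has covering dimension at most $2N-r$. The assertion therefore holds for any subquotient of $Q_m$ generated by one local section. The sheaf $Q_m$ is a filtered union of finite extensions of these.
\end{proof}

Let $Y'\subset Y$ be the zero set of a holomorphic submersion to $\bC^e$. Multiplication by the Thom class gives a \emph{Gysin map} $h_i(F|_{Y'})\to h_i(F)$, natural in $F$ and compatible with composition. The sheaves $F_k$ and $Q_k$ are compatible with restriction, and for $Q_0$ the Gysin map is induced by the inclusion.

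Call a graded homomorphism \emph{$c$-connected} if it is bijective in degrees below $c$ and surjective in degree $c$. The five lemma, applied to \eqref{eq:ses} for $k=m-1,\dots,0$, gives the following. It applies equally to filtered colimits of Gysin maps.

\begin{lemma}\label{lem:five}
If the Gysin map is $(c+k)$-connected for $F_k$ whenever $k<m$, and $(c+m)$-connected for $Q_m$, then it is $c$-connected for $Q_0$.\qed
\end{lemma}

\subsection{Finite-dimensional approximations}
For a finite-dimensional complex subspace $W\subset\mathcal B$, let $Y_W\subset\cY$ be the set where $\beta\in W$. Equation \eqref{eq:Y} is holomorphic in $(P,\beta)$. By Proposition \ref{prop:lin}(i), $Y_W$ is a complex manifold of dimension $N_W=\dim H^0(E)+\dim W$, and
\begin{equation}\label{eq:subm}
(P,\beta)\longmapsto(\beta,j_\fd P)\quad\text{is a submersion on $Y_W$ for each admissible $\fd$.}
\end{equation}
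The manifold $Y_0$ consists of the reduced holomorphic polynomials. For a jet $y$ along an admissible divisor, possibly zero, write $\cY(y)$ and $Y_W(y)$ for the subspaces with that jet.

\begin{lemma}\label{lem:approx}
A map from a finite CW pair to $(\cY(y),Y_W(y))$ can be moved into some $Y_{W'}(y)$ by an arbitrarily small homotopy that is fixed on the subcomplex.
\end{lemma}

\begin{proof}
We may assume that a neighbourhood of the subcomplex maps to $Y_W(y)$. Using a fine partition of unity on the parameter space, approximate the family $\beta$ by convex combinations of finitely many of its values, leaving it unchanged on the subcomplex. Proposition \ref{prop:lin}(i) provides a continuous family of right inverses of $(D,j_\fd)$. The implicit function theorem then lifts the linear homotopy of $\beta$ to $\cY(y)$.
\end{proof}

From now on $m=\lfloor\ell/2\rfloor$, so the range in Theorem \ref{thm:b} is $i\leq m-1$.

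\begin{proposition}\label{prop:fibres}
Let $Z\subset\Sigma$ have $k<m$ points, and let $y$ be a jet along $2Z$. Then $H_i(Y_0(y))\to\colim_WH_i(Y_W(y))$ is an isomorphism for $i\leq m-k-1$.
\end{proposition}

\begin{proof}
Add $m-k$ further points to $2Z$ to get an admissible divisor $\fd$. By \eqref{eq:subm}, the polynomials with a multiple root over each of the new points have real codimension $2(m-k)$ in $Y_W(y)$. They have the same codimension in the affine space of holomorphic polynomials with jet $y$, where they include all the non-reduced ones. By general position, $Y_0(y)$ is $(m-k-1)$-connected.

Likewise, a sphere of dimension at most $m-k-1$ in $Y_W(y)$ can be made smooth and moved off this locus. Theorem \ref{thm:def} deforms it within $\cY(y)$ into $Y_0(y)$, where it contracts. By Lemma \ref{lem:approx}, it contracts in some $Y_{W'}(y)$. So the homotopy colimit of the $Y_W(y)$ is also $(m-k-1)$-connected.
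\end{proof}

\subsection{The relative homology}
Write a point of the jet bundle $J^1E$ locally as a pair $(f,h)$, with $f$ monic of degree $d$ and $\deg h<d$. The jet of $P$ is $(P,\partial P/\partial z)$. Let $\fT\subset J^1E$ be the subvariety where $f$, $f'$ and $h$ have a common root. It has codimension $2$ in each fibre.

Let $\cX\subset\cY$ be the open set of pairs whose jets miss $\fT$ at every point of $\Sigma$. Put $X_W=\cX\cap Y_W$, so that $X_0=U_d(L)$.

\begin{proposition}\label{prop:X}
The group $H_i(\cX,U_d(L))$ vanishes for $i\leq m-1$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:approx}, it is enough to show that $H_*(X_0)\to\colim_WH_*(X_W)$ is $(m-1)$-connected. Let $\Delta\subset Y_W\times\Sigma$ be the closed set where the jet of $P$ at $z$ lies in $\fT$. Its projection to $Y_W$ is proper, and has finite fibres because $P$ is reduced. We check the hypotheses of Lemma \ref{lem:five} with $c=m-1$.

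Since $2m\leq\ell$, statement \eqref{eq:subm} shows that $\Delta_m$ is a finite union of manifolds of real dimension at most $2N_W+2m-4m$. By Lemma \ref{lem:dim}, $h_i(Q_m)=0$ for $i<2m$ and for all $W$, including $W=0$. So the Gysin map for $Q_m$ is $(2m-1)$-connected.

For $k<m$, let $A_k$ be the variety of pairs $(Z,y)$, where $|Z|=k$ and $y$ is a jet along $2Z$ that lies in $\fT$ at each point. Its real dimension is $2k(2d-1)$. The map $\Delta_k\to A_k$ has fibres $Y_W(y)$, which are complex manifolds of dimension $N_W-2dk$, and the sign system is pulled back from $A_k$. By base change and Poincar\'e duality in the fibres, the Leray spectral sequence with compact supports reads
\[
H_c^{2k(2d-1)-a}(A_k;\mathcal H_b\otimes\bZ^{\mathrm{sgn}})\Longrightarrow h_{2k+a+b}(F_k),\qquad a,b\geq0,
\]
where the sheaf $\mathcal H_b$ has stalks $H_b(Y_W(y))$.

By \eqref{eq:subm}, the Thom classes restrict to Thom classes on the fibres. So the Gysin maps act on these stalks through the inclusions. Filtered colimits are exact and commute with $H_c^*$. By Proposition \ref{prop:fibres}, the map from $W=0$ to the colimit is an isomorphism on the rows $b\leq m-k-1$. It is therefore $(m+k-1)$-connected on $h_*(F_k)$.
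\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:b}]
Combine Proposition \ref{prop:X} with Propositions \ref{prop:straight} and \ref{prop:symp} of the appendix.
\end{proof}

\subsection{The scanning map}
Aumonier's theorem \cite[Theorem 1.1]{Au1} applies to an $e$-jet ample bundle $E$ on a smooth projective curve and a closed subvariety $\fT\subset J^1E$ of codimension at least $2$. It states that the jet map, from the holomorphic sections whose jets miss $\fT$ to the continuous sections $\Gamma(J^1E\setminus\fT)$, is an isomorphism on integral homology in degrees $*<\frac{e-1}2$. Our bundle is $(n-2g)$-jet ample by Riemann--Roch. Together with Theorem \ref{thm:b}, this gives
\begin{equation}\label{eq:zigzag}
H_i(\cS_d(L))\xleftarrow{\ \cong\ }H_i(U_d(L))\xrightarrow{\ \cong\ }H_i(\Gamma(J^1E\setminus\fT)),\qquad i\leq\tfrac{n-2g-3}2 .
\end{equation}

Let $R_d\subset\bC^{2d}$ be the fibre of $J^1E\setminus\fT$. It is $2$-connected, since its complement has real codimension $4$. Resolve that complement as in Section \ref{ss:res}, by marking common roots of $f$, $f'$ and $h$. Then $\Delta_k$ is an affine bundle of rank $2d-3k$ over the unordered configuration space $C_k(\bC)$ if $2k\leq d$, and is empty otherwise.

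\begin{proof}[Proof of Corollary \ref{cor:c}]
We have $H_c^*(C_k(\bC);\bQ^{\mathrm{sgn}})=0$ for $k\geq2$ \cite{Va}. Only $k=0,1$ contribute, so $R_d$ is rationally $S^3$, that is, a $K(\bQ,3)$. The structure group of the bundle is connected, so the bundle is rationally trivial over $\Sigma$. Its space of sections is then rationally $\prod_{j=0}^2K(H^j(\Sigma;\bQ),3-j)$ \cite{Mo}. Now use \eqref{eq:zigzag}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:a}]
Let $\mathrm{Rat}_d\subset\bC^{3d}$ be the space of triples $(h,u,f)$ without a common root, where $f$ is monic of degree $d$ and $\deg h,\deg u<d$. Then $R_d$ is its affine section $u=f'$. The space $\Delta_k$ for $\mathrm{Rat}_d$ is an affine bundle of rank $3d-3k$ over $C_k(\bC)$. So the Gysin map for $F_k$ is an isomorphism for $k<m'=\lfloor d/2\rfloor+1$, while $h_i(Q_{m'})=0$ on both sides for $i<4m'$.

Both spaces are simply connected, so Lemma \ref{lem:five} shows that $R_d\to\mathrm{Rat}_d$ is $(3m'-1)$-connected. By Segal's theorem \cite{Se}, $\mathrm{Rat}_d\to\Omega^2_d\CP^2$ is $3d$-connected. In particular, $(f,h)\mapsto[h:f':f]$ is a $d$-connected map $R_d\to\Omega^2_d\CP^2$.

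We apply this map over each point of $\Sigma$, using the Chern connection $\nabla$ of $L$. The target of scanning is the bundle of affine complex lines in $TL$, compactified by one point in each fibre. We identify it with $\bP(T^*L\oplus\epsilon)$, letting $[\alpha:c]$ be the line $\alpha+c=0$. Since $\Sigma$ has dimension $2$, we get a $(d-2)$-connected map from $\Gamma(J^1E\setminus\fT)$ to the degree $d$ sections that tend to the base point at infinity. These form a space weakly equivalent to that of compactly supported sections.

The resulting map on $U_d(L)$ is $P\mapsto[\nabla P:P]$. This section and the scanning section both meet $\bP(T^*L)$ exactly along the curve. There they have the same value and, up to a positive factor, the same invertible normal derivative. The complement of $\bP(T^*L)$ is a vector bundle over $L$. So the two sections are homotopic in families, by interpolating first near the curve and then linearly away from it. The theorem now follows from \eqref{eq:zigzag}.
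\end{proof}

\appendix
\section{Symplectic surfaces and positive polynomials}

A \emph{vertical point} of a polynomial $P$ is a point of $L$ where $P=P_w=0$. Call $P$ \emph{positive} if $|P_{\bar z}|<|P_z|$ at every vertical point, and let $\cP$ be the space of positive polynomials. The zero set $Z(P)$ of such a polynomial is a smooth oriented surface. The projection $\pi$ preserves its orientation away from the vertical points. At a vertical point, its oriented tangent plane is that of the fibre.

Equation \eqref{eq:Y} forces $P_{\bar z}=0$ at vertical points, so forgetting $\beta$ gives a map $\cX\to\cP$. Below, we represent homology classes relative to $U_d(L)$ by smooth families over a pair $(T,A)$. Here $T$ is a compact manifold, possibly with boundary, and the family is algebraic near the compact subset $A$.

\subsection{Positive polynomials}

\begin{proposition}\label{prop:straight}
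The map $H_*(\cX,U_d(L))\to H_*(\cP,U_d(L))$ is surjective.
\end{proposition}

\begin{proof}
Let $P_s$ be a family in $\cP$. Let $\Xi_\mu\subset T\times L$ be the compact set of roots of multiplicity at least $\mu$. Suppose first that the surfaces are complex curves near $\Xi_2$. Locally in $(s,z)$, the polynomial is then a product of coprime factors, each of which is either holomorphic or of the form $w-w_i$. Define $\beta_s$ to be $0$ modulo the former and $\db w_i$ modulo the latter. This lifts the family to $\cX$, with $\beta_s=0$ near $A$.

We reach this situation by descending induction on $\mu\geq2$. Assume that the surfaces are complex near $\Xi_{\mu+1}$. Near a point of $\Xi_\mu\setminus\Xi_{\mu+1}$, let $Q_s$ be the monic factor of degree $\mu$ formed by the nearby roots, and let $c_s(z)$ be their mean. By positivity, the function $z\mapsto Q_s(z,c_s(z))$ has a single nearby zero $z(s)$, which depends smoothly on $s$. Any nearby root of multiplicity $\mu$ lies over $z(s)$.

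The part of $\Xi_\mu$ still to be treated is thus a finite union of compact pieces, each lying in a coordinate chart and projecting injectively to $T$. We treat them in turn, without changing $\Xi_\mu$.

Near one piece, translate so that $z(s)=0$. Cut off $\db Q_s$ between the radii $r$ and $2r$, apply the Cauchy transform to its coefficients, and subtract a complex affine function of $z$. This gives a polynomial $u_s$ in $w$, of degree less than $\mu$, with
\[
\db u_s=\db Q_s\ \text{ for }|z|<r,\qquad u_s=\partial_zu_s=0\ \text{ at }z=0 .
\]
If $r$ is small, then $u_s=0$ for $s$ near $A$, and also near the parameters at which this root has already been treated.

Take a cutoff $\chi(z)\in[0,1]$ that is $1$ near $0$, is supported in $|z|\leq\varepsilon<r$, and satisfies $|z||d\chi|\leq\varepsilon$. Take also a cutoff $\kappa(s)$ that is $1$ near the projection of the piece. Replace $Q_s$ by
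\[
Q_s^\lambda=Q_s-\lambda\kappa\chi u_s,\qquad 0\leq\lambda\leq1 .
\]
Then
\[
Q^\lambda=Q+O(\varepsilon),\qquad Q^\lambda_z=Q_z+O(\varepsilon),\qquad Q^\lambda_{\bar z}=(1-\lambda\kappa\chi)Q_{\bar z}+O(\varepsilon).
\]
So positivity is preserved for small $\varepsilon$. Close enough to the piece $Q_w$ is small, and the same estimates keep the derivative of $z\mapsto Q^\lambda_s(z,c^\lambda_s(z))$ in a convex set of invertible maps. This function therefore still vanishes only at $0$, and $\Xi_\mu$ is unchanged. Finally, $Q^1_s$ is holomorphic near the piece.
\end{proof}

\subsection{Symplectic surfaces}
We use the following theorem of Gromov and McDuff \cite{Gr,Mc}. Suppose that the fibre class $F$ of $\bar L$ is not a sum of two or more classes of nonconstant $J$-holomorphic spheres, for any $\omega$-tame $J$. Then, for each such $J$, the spheres in class $F$ are the fibres of a smooth fibration, which depends smoothly on $J$.

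The hypothesis is clear for $g>0$, where $F$ generates the spherical classes. For $g=0$, a simple curve in class $a\Sigma_\infty+bF$ satisfies $(a-1)(2b-2-na)\geq0$, by adjunction. If $a<0$, this gives $b\leq0$, which contradicts positivity of area. So every summand of $F$ has $a=0$ and $b\geq1$, and there is only one.

\begin{proposition}\label{prop:symp}
If $H_i(\cP,U_d(L))=0$, then $H_i(\cS_d(L),U_d(L))=0$.
\end{proposition}

\begin{proof}
Let $C_s$ be a family of symplectic surfaces representing a relative class, and let $J_0$ be the complex structure of $\bar L$.

\emph{Step 1: almost-complex structures.} Choose compatible complex structures on $TC_s$ and on its symplectic normal bundle, and a holomorphic structure on the latter. Take the natural ones for $s$ near $A$. The exponential map gives an integrable structure near $C_s$, which is tame on a small neighbourhood.

For $s$ near $A$, join this structure to $J_0$ by pulling back $J_0$ along $v\mapsto\exp(\lambda v)$ and letting $\lambda\to0$. These structures are integrable and agree along $C_s$. Let $\lambda$ depend on $s$, and extend using the contractibility of the space of tame structures. We get tame structures $J_s$ that make $C_s$ holomorphic and are integrable near it. We may take $J_s=J_0$ near $\Sigma_\infty$, and also for $s$ near $A$. Choose tame paths $J_{s,t}$ from $J_0$ to $J_s$ with these last two properties.

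\emph{Step 2: polynomials.} Each $J_{s,t}$-fibre meets $\Sigma_\infty$ once, transversely. Consider its biholomorphisms to the standard fibre through the same point that fix this point and induce the identity on the normal bundle of $\Sigma_\infty$. They form an affine line. We can therefore choose them smoothly, and obtain diffeomorphisms $\Phi_{s,t}$ of $\bar L$ that fix $\Sigma_\infty$. We take $\Phi_{s,t}=\mathrm{id}$ when $t=0$ or $s$ is near $A$.

The $J_s$-holomorphic local equations of $C_s$ are holomorphic along the $J_s$-fibres. By Weierstrass preparation with smooth parameters, $\Phi_{s,1}(C_s)=Z(P_s)$ for a smooth family of polynomials. The orientation that $J_{s,t}$ induces on the normal bundle of its fibres agrees with that of $\Sigma$ along $\Sigma_\infty$, and hence everywhere. So $P_s$ is positive.

By hypothesis, the class of the family $P_s$ vanishes in $H_i(\mathcal K,\mathcal K_0)$ for some compact pair $(\mathcal K,\mathcal K_0)\subset(\cP,U_d(L))$.

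\emph{Step 3: symplectic forms.} Give $L$ a metric with positive curvature form $\sigma$, of total area $n$, and put $r=\log|w|$. Consider
\[
\theta=a\,\pi^*\sigma+dd^c\psi(r)=(a-\psi')\,\pi^*\sigma+\psi''\,dr\wedge d^cr,\qquad a=\omega(\Sigma)/n .
\]
Here $\psi$ is convex, vanishes for $r\leq r_0$, and has constant slope $\omega(F)$ for large $r$. We have $a-\omega(F)=\omega(\Sigma_\infty)/n>0$. So $\theta$ is a semipositive $(1,1)$-form on $\bar L$, cohomologous to $\omega$.

The forms $\omega_{s,t}=(\Phi_{s,t})_*\omega$ are positive on the fibres and on $\Sigma_\infty$. Choose $r_0$ so large that they are positive on the horizontal planes $\ker(dr\wedge d^cr)$ for $r\geq r_0$, and that $Z(P)\subset\{r<r_0\}$ for all $P\in\mathcal K$. Then $\omega_{s,t}\wedge\theta\geq0$, so $\omega_{s,t}+K\theta$ is symplectic for every $K\geq0$.

On $Z(P)$, the form $\theta$ is nonnegative and vanishes only at the vertical points, where $\omega_{s,t}$ is positive. Hence there is a $K_0$ such that $\omega_{s,t}+K_0\theta$ is positive on $Z(P)$ for all $s$, $t$ and $P\in\mathcal K$.

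Moser's argument gives diffeomorphisms $\varphi_{s,t,K}$ that pull $\omega+K\Phi_{s,t}^*\theta$ back to $(1+K)\omega$. They are the identity for $K=0$, and $\varphi_K=\varphi_{s,0,K}$ is independent of $s$. The map $P\mapsto\varphi_{K_0}^{-1}Z(P)$ on $\mathcal K$, together with the homotopy $\varphi_K^{-1}Z(P)$ on $\mathcal K_0$, defines a homomorphism
\[
H_i(\mathcal K,\mathcal K_0)\lra H_i(\cS_d(L),U_d(L)).
\]

Finally, the surface $\varphi_{s,t,K}^{-1}\Phi_{s,t}^{-1}Z(P_s)$ is $\omega$-symplectic whenever $t=1$, or $K=K_0$, or $s\in A$. It equals $C_s$ if $(t,K)=(1,0)$, and also if $s\in A$ and $K=0$. Following the two edges from $(1,0)$ to $(0,K_0)$ shows that our homomorphism sends the class of $P_s$ to the class of $C_s$. The latter is therefore zero.
\end{proof}

\end{document}
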